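\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newenvironment{prf}{\noindent\textsl{Proof. }}{\hfill\rule{1ex}{1.5ex}\vskip2ex}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lcm}{\operatorname{lcm}}
\begin{document}
\parskip 1ex
\parindent 0ex
\title{A Dichotomy for Rational Self-Maps of Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $X$ be a very general complex hypersurface of degree $d$ and of any
dimension. We show that the degree of a dominant rational self-map of $X$ is
$0$ or $1$ modulo the single number $\lcm(1,2,\ldots,2\lfloor (d-1)/6\rfloor)$.
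So the parity of the degree determines its residue at all primes up to about
$d/3$. To prove this we degenerate $X$ to a union of two varieties, one of
which is fibered over a variety of general type. The generic fiber degenerates
in turn to diagonal hypersurfaces of two different degrees, and comparing their
degree formulas ties the primes together.
\end{abstract}

\section{Introduction and History}

This paper concerns the question of which integers are degrees of rational
self-maps of a hypersurface. We work over $\CC$ and write
$L(k)=\lcm(1,\ldots,k)$, with $L(0)=1$. Our result is the following.

\begin{thm}\label{main}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$, with
$n\ge1$. More generally, let $X$ be a very general member of $|dH|$, where $H$
is very ample on a smooth projective variety $W$ of dimension $n+1$. Put
$Q=\lfloor (d-1)/3\rfloor$, and let $\varphi:X\dashrightarrow X$ be a dominant
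rational map.
\begin{enumerate}
\item[(i)] If $\deg\varphi$ is odd, then $\deg\varphi\equiv1$ modulo $L(Q)$.
\item[(ii)] If $\deg\varphi$ is even, then $\deg\varphi\equiv0$ modulo
$L(2\lfloor Q/2\rfloor)$.
\end{enumerate}
\end{thm}

Thus in every dimension the degree is $0$ or $1$ modulo $12$ when $d\ge13$,
modulo $60$ when $d\ge19$, and modulo $840$ when $d\ge25$. By the prime number
theorem, a dominant self-map which is not birational has degree at least
$e^{(1/3+o(1))d}$.

Beauville showed in \cite{Be} that a smooth hypersurface with $d\ge3$ and
$n\ge2$ has no regular self-map of degree greater than one. Rational self-maps
of degree greater than one are also excluded in the general type range and, by
X.~Chen \cite{Ch}, on very general Calabi--Yau hypersurfaces of dimension at
least two. The Fano range is different. When $n$ is large compared with $d$ the
hypersurface is unirational \cite{HMP}, and composing a parametrization with
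maps to $\PP^n$ gives self-maps of infinitely many degrees.

The closest earlier result is due to N.~Chen and Stapleton \cite{CS}. For a very
general hypersurface with $n\ge3$ they prove that $\deg\varphi$ is $0$ or $1$
modulo a prime $p$, provided that $d\ge p\lceil (n+3)/(p+1)\rceil$. They use
Koll\'ar's degeneration \cite{K1} to an inseparable cyclic cover in
characteristic $p$, and specialize $\varphi$ to that cover. The cover must carry
differential forms. For this reason the first nontrivial congruence, at $p=3$,
needs $d\ge 3(n+3)/4$. Each prime is treated in its own characteristic, and the
residues at different primes are not related to one another.

For the decomposition of the diagonal, the dependence on $n$ has been weakened
and then removed. Schreieder shows in \cite{Sc} that the torsion order of a very
general Fano hypersurface is divisible by every positive integer up to
$d-\log_2n$. Hotchkiss \cite{Ho}, for $d\ge5$, and B\"ohning, von Bothmer,
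Pirutka and Zhang \cite{BBPZ}, for $d=4$, prove stable irrationality in all
dimensions. These theorems constrain the degrees of maps to $X$ from a rational
variety. They make no assertion about arbitrary self-maps.

Theorem \ref{main} differs from the result of \cite{CS} in two ways. It has no
condition on $n$, and it gives \textbf{the same residue at all the primes}. For
example, separate congruences modulo $3$ and modulo $4$ would allow the degrees
$4$ and $9$, and Theorem \ref{main} excludes both for $d\ge13$. On the other
hand, when $d$ is close to $n$ the result of \cite{CS} reaches primes larger
than $d/3$, which we do not. We also do not decide whether self-maps of odd
degree greater than one exist.

We follow \cite{CS} in specializing the self-map and discarding the ruled
components. Our family is a higher codimension version of Mori's degeneration to
a cyclic cover (see \cite{K1}), and it stays in characteristic zero. In place of
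differential forms we use a congruence modeled on Rost's degree formula
\cite{Me}. The idea of extracting divisibility by smaller degrees from a
hypersurface with independent coefficients appears in the work of
Chatzistamatiou and Levine \cite{CL}, over a field which is not algebraically
closed.

Section \ref{val} collects the facts about valuations that we use. Section
\ref{formulas} proves the degree formula for diagonal hypersurfaces. Section
\ref{family} constructs the degeneration. In Section \ref{proof} we apply the
formula twice to its special fiber, deduce Theorem \ref{main}, and give an
application to fibrations in abelian varieties.

\section{Results on valuations}\label{val}

A field extension of $k$ is called \textbf{ruled} over $k$ if it has the form
$\kappa(y)$, with $k\subset\kappa$ and $y$ transcendental over $\kappa$. All our
fields contain $\CC$.

\subsection{Residue fields}

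If a discrete valuation is extended in all possible ways to a field extension of
degree $\delta$, with ramification indices $e_i$ and residue degrees $f_i$, then
\begin{equation}\label{ef}
\delta=\sum e_if_i .
\end{equation}
We need two classical criteria for a residue field to be ruled.

\begin{lemma}[\cite{Ab} Proposition 3; see also \cite{K2} VI.1]\label{abh}
Let $R$ be a regular local ring of dimension $c\ge2$ with residue field $k$. Let
$v$ be a discrete valuation of its fraction field which dominates $R$, and whose
residue field has transcendence degree $c-1$ over $k$. Then the residue field of
$v$ is ruled over $k$.
\end{lemma}

\begin{lemma}[\cite{Oh}]\label{ohm}
Let $v$ be a valuation of $\kappa(y)$. Its residue field is either algebraic or
ruled over the residue field of $v|_\kappa$.
\end{lemma}

\subsection{Specializing a self-map}

\begin{lemma}\label{spec}
Let $\cX$ be a regular scheme, flat and projective over $\CC[[t]]$, with
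geometrically irreducible generic fiber of dimension $n$. Suppose that the
special fiber is reduced and has two components $Y$ and $A$, which are smooth
and meet transversally. Suppose also that the geometric generic fiber has a
dominant rational self-map of degree $\delta$.

Then $\delta=\sum e_i[\kappa_i:\CC(A)]$ for some positive integers $e_i$ and
finite extensions $\kappa_i$ of $\CC(A)$, where each index $i$ is assigned one of
the following types:
\begin{enumerate}
\item[(a)] $\kappa_i$ is ruled over $\CC$;
\item[(b)] $\kappa_i\cong\CC(Y)$ over $\CC$;
\item[(c)] $\kappa_i\cong\CC(A)$ over $\CC$, and $e_i=1$.
\end{enumerate}
At most one index is assigned type (c).
\end{lemma}

\begin{prf}
The self-map $\varphi$ is defined over $K=\CC((s))$, where $s^\nu=t$ for some
$\nu$. After this base change, $\cX$ has singularities $xy=s^\nu$ along
$Y\cap A$, with $x$ and $y$ local equations of $Y$ and $A$. The standard
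resolution $\cX'$ has reduced special fiber, whose components are $Y$, $A$ and
$\PP^1$-bundles over the components of $Y\cap A$.

Let $M$ be the function field of $\cX'$ and $w$ the valuation defined by $A$. The
map $\varphi$ gives a $K$-embedding $\varphi^*:M\to M$ of degree $\delta$. Let
$w_i$ be the extensions of $w$ along this embedding, with residue fields
$\kappa_i$. The formula for $\delta$ is then (\ref{ef}).

Each $w_i$ lies over the $s$-adic valuation, so it has a center on the special
fiber of $\cX'$. Moreover $\kappa_i$ has transcendence degree $n$ over $\CC$. If
the center has codimension $c\ge2$ in $\cX'$, then it has dimension $n+1-c$, and
Lemma \ref{abh} gives type (a). Otherwise $w_i$ is the valuation of a component.
The $\PP^1$-bundles give type (a), and $Y$ gives type (b). The only remaining
case is $w_i=w$. Here $e_i=1$, because $s$ is a uniformizer of $w$ and
$\varphi^*s=s$.
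\end{prf}

\section{Degree formulas}\label{formulas}

Let $F$ be a smooth, projective, geometrically irreducible variety of dimension
$D\ge1$ over a field $k$. For a $D$-cycle $\gamma$ on $F\times F$, define
$\deg_1\gamma$ and $\deg_2\gamma$ by $(p_j)_*\gamma=(\deg_j\gamma)[F]$. These
numbers depend only on the rational equivalence class of $\gamma$, and they do
not change when $k$ is extended.

\begin{defn}
Let $q\ge2$. We say that $F$ satisfies the \textbf{degree formula modulo $q$} if
$\deg_1\gamma\equiv\deg_2\gamma \pmod q$ for every $\gamma$. A \textbf{uniruling}
of $F$ of degree $f$ is an extension of $k(F)$ of degree $f$ which is ruled over
$k$.
\end{defn}

\begin{lemma}\label{conseq}
Suppose that $F$ satisfies the degree formula modulo $q$. Then $F(k)=\emptyset$,
every dominant rational self-map of $F$ over $k$ has degree $1$ modulo $q$, and
every uniruling of $F$ has degree $0$ modulo $q$.
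\end{lemma}

\begin{prf}
A point $x\in F(k)$ would give the cycle $F\times x$, with degrees $1$ and $0$.
For a self-map, apply the formula to its graph.

Let $\kappa(y)\supset k(F)$ be a uniruling of degree $f$, and let
$x\in F(\kappa(y))$ be the corresponding point. It extends to a morphism
$\PP^1_\kappa\to F$, so there is a point $x'\in F(\kappa)$. Let $\Gamma$ be the
closure of the image of $(x,x')$ in $F\times F$, and put
$\gamma=[\kappa(y):k(\Gamma)]\,\Gamma$. Then $\deg_1\gamma=f$. Since $\kappa$ has
transcendence degree $D-1$ over $k$, we have $\deg_2\gamma=0$.
\end{prf}

The next lemma uses the projective bundle argument familiar from work on the
Franchetta property (see \cite{FLV}). It is important for us that $q$ need not be
a prime power.

\begin{lemma}\label{generic}
Let $m,q\ge2$. The hypersurface
$$F^{\rm gen}=\{e_0^q+t_1e_1^q+\cdots+t_me_m^q=0\}\subset\PP^m$$
over $\CC(t_1,\ldots,t_m)$ satisfies the degree formula modulo $q$.
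\end{lemma}

\begin{prf}
The product $F^{\rm gen}\times F^{\rm gen}$ is the generic fiber of the first
projection of
$$I=\Big\{(t,e,e')\in\PP^m\times\PP^m\times\PP^m:\
\sum_{i=0}^m t_ie_i^q=\sum_{i=0}^m t_i{e_i'}^{q}=0\Big\}.$$
Let $\Sigma\subset\PP^m\times\PP^m$ be the set of pairs $(e,e')$ for which the
vectors $(e_i^q)$ and $({e_i'}^{q})$ are proportional. It is the union of the
graphs of the elements of $\mu_q^m$, acting diagonally on $\PP^m$.

Over the complement of $\Sigma$, the scheme $I$ is the projectivization of a
vector bundle of rank $m-1$. So the Chow ring of this open subset of $I$ is
generated by the hyperplane classes $\tau,\xi,\xi'$ of the three factors.
Restriction to the generic fiber is surjective on Chow groups and kills $\tau$.

By the localization sequence, ${\rm CH}_{m-1}(F^{\rm gen}\times F^{\rm gen})$ is
therefore generated by the monomials $\xi^j{\xi'}^{m-1-j}$ and by the graphs of
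the elements of $\mu_q^m$ acting on $F^{\rm gen}$. The graphs have degrees
$(1,1)$. The monomials have degrees $(q,0)$, $(0,0)$ or $(0,q)$.
\end{prf}

We now show that the formula can be detected at a single degenerate fiber of a
family. Let $Z$ be a smooth irreducible complex variety of dimension $r$, and let
$x_1,\ldots,x_r$ be local parameters at a closed point $z$. They give an
inclusion
$$\CC(Z)\subset\hat k=\CC((x_1))\cdots((x_r)).$$

\begin{lemma}\label{local}
Let $2\le m\le r$ and $1\le a<q$. Let $g,h\in\cO_{Z,z}$ with $h(z)\ne0$. Then the
hypersurface
$$F=\Big\{he_0^q+\sum_{i=1}^m x_i\,(e_i^q+g\,e_i^ae_0^{q-a})=0\Big\}\subset\PP^m$$
is smooth. It satisfies the degree formula modulo $q$ over $\hat k$, and hence
also over $\CC(Z)$.
\end{lemma}

\begin{prf}
After scaling $e_0$ we may assume that $h(z)=1$. Put $y_i=x_i^{1/q}$ for $i\le m$
and $y_i=x_i$ for $i>m$. In the coordinates $u_0=e_0$ and $u_i=y_ie_i$ the
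equation becomes
$$hu_0^q+\sum_{i=1}^m u_i^q+g\sum_{i=1}^m y_i^{q-a}u_i^au_0^{q-a}=0 .$$
This defines a projective scheme $\mathcal F$ over $\CC[[y_1,\ldots,y_r]]$ whose
closed fiber is the Fermat hypersurface $\Phi=\{\sum u_i^q=0\}$. So $\mathcal F$
is smooth over its base, and $F$ is smooth. The group $G=\mu_q^m$ acts on
$\mathcal F$ by multiplying both $y_i$ and $u_i$ by $\zeta_i$, for $1\le i\le m$.

Let $\gamma$ be an $(m-1)$-cycle on $F\times F$ over $\hat k$. It gives a
$G$-invariant cycle on $\mathcal F\times\mathcal F$ over the field
$\CC((y_1))\cdots((y_r))$. Specialize this cycle to $y_r=0$, then to $y_{r-1}=0$,
and so on. Each step is a specialization in a smooth projective family over a
discrete valuation ring. It commutes with $G$ and preserves both degrees
(\cite{Fu}, 20.3). We obtain a $G$-invariant cycle $\gamma_0$ on
$\Phi\times\Phi$ with the same degrees as $\gamma$.

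Extend the scalars of $\gamma_0$ to $\CC(y_1,\ldots,y_m)$. The result is invariant
under the simultaneous action of $G$ on the $y_i$ and the $u_i$. This action is
the Galois descent datum for $F^{\rm gen}$, with $t_i=y_i^q$. So the cycle
descends to $F^{\rm gen}\times F^{\rm gen}$, and Lemma \ref{generic} applies.
\end{prf}

\section{Hypersurfaces and Fermat Fibrations}\label{family}

From now on $W$, $H$, $n$ and $d$ are as in Theorem \ref{main}. We first reduce to
a one-parameter family, and then construct the family that we need.

\subsection{Very General Hypersurfaces}

\begin{lemma}\label{spread}
Fix $\delta\ge1$. Either a very general member of $|dH|$ has no dominant rational
self-map of degree $\delta$, or there is a dense open set $U\subset|dH|$ such that
the geometric fiber over every scheme-theoretic point of $U$ has one.
\end{lemma}

\begin{prf}
Consider the relative Hilbert scheme of the self-product of the family of smooth
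members. It is a countable union of schemes of finite type. In each of them, the
geometrically integral subschemes of dimension $n$ with degrees $(1,\delta)$ form
a constructible set. The images of these sets in $|dH|$ are constructible. If
none is dense we are in the first case. If one is dense, it contains a dense open
set.
\end{prf}

By Kodaira vanishing and Castelnuovo--Mumford regularity, $K_W+(n+2)H$ is
globally generated. So a smooth member of $|dH|$ is of general type when
$d\ge n+3$. A dominant rational self-map of a variety of general type is
birational, as one sees by comparing canonical volumes. Thus only the case
$d\le n+2$ needs an argument.

\subsection{The Degenerate Hypersurface}\label{construction}

Fix integers $a$ and $b$ with $2\le a<b$ and $3b<d\le n+2$. In particular
$n\ge8$. Put $m=\lceil (n+3)/3\rceil$ and $r=n+1-m$. Then
\begin{equation}\label{numbers}
3m\ge n+3,\qquad b<m,\qquad m+1\le r<n .
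\end{equation}
The inequality $m+1\le r$ says that $2m\le n$. For $n=8,9$ it holds because
$m=4$, and for $n\ge10$ because $m\le(n+5)/3$.

Choose general sections $G_1,\ldots,G_m$ of $3H$ and let $Z$ be their common zero
locus. It is smooth and irreducible of dimension $r$, and $K_Z=(K_W+3mH)|_Z$ is
very ample. Therefore $Z$ is not uniruled, every dominant rational self-map of
$Z$ is an automorphism, and $\Aut(Z)$ is finite.

Take sections
$$\ell_1,\ldots,\ell_m\in H^0(W,(d-3b)H),\qquad g\in H^0(W,3(b-a)H),\qquad
h\in H^0(W,dH),$$
and consider the family of members of $|dH|$ given by
\begin{equation}\label{ft}
f_t=\sum_{i=1}^m\ell_iG_i^b+t^{b-a}g\sum_{i=1}^m\ell_iG_i^a+t^bh .
\end{equation}

Blow up $W\times\mathbb A^1$ along $Z\times\{0\}$. The exceptional divisor $P$ is a
$\PP^m$-bundle over $Z$. If $\eta$ is its equation, we can write $t=\eta e_0$ and
$G_i=\eta e_i$, where $e_0,\ldots,e_m$ are sections of line bundles with no
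common zero. The fiber over $t=0$ is $\widetilde W+P$, where
$\widetilde W=\{e_0=0\}$ is the blowup of $W$ along $Z$. Dividing (\ref{ft}) by
$\eta^b$ gives the equation
\begin{equation}\label{model}
he_0^b+\sum_{i=1}^m\ell_i\,(e_i^b+g\,e_i^ae_0^{b-a})=0 .
\end{equation}
Let $\cX$ be the scheme over $\CC[[t]]$ which it defines. Put
$Y=\cX\cap\widetilde W$ and $A=\cX\cap P$, and let $\pi:A\to Z$ be the projection.
Near any point of $Z$ we trivialize $H$ and regard $\ell_i$, $g$ and $h$ as
functions.

\begin{lemma}\label{choice}
For a general choice of $(\ell_1,\ldots,\ell_m,g,h)$ the following hold.
\begin{enumerate}
\item[(a)] The scheme $\cX$ is regular and flat over $\CC[[t]]$, with
geometrically irreducible generic fiber. Its special fiber is $Y+A$, where $Y$
and $A$ are smooth and irreducible and meet transversally.
\item[(b)] There is a point $z_0\in Z$ with $h(z_0)\ne0$ at which
$\ell_1,\ldots,\ell_m$ are part of a system of local parameters. Moreover $z_0$
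can be chosen so that the fiber of $\pi$ over $\sigma(z_0)$ is a smooth
hypersurface for every $\sigma\ne1$ in $\Aut(Z)$.
\item[(c)] The divisor $Z_1=Z\cap\{h=0\}$ is smooth and irreducible. It has a
point $z_1$ with $g(z_1)\ne0$ at which $\ell_1,\ldots,\ell_m$ are part of a system
of local parameters of $Z_1$.
\end{enumerate}
\end{lemma}

\begin{prf}
(a) For fixed $g$, the equations (\ref{model}) form a linear system without base
points as the $\ell_i$ and $h$ vary. By Bertini's theorem a general member meets
$\widetilde W$, $P$ and $\widetilde W\cap P$ transversally. This gives the
assertions on regularity, flatness, smoothness and transversality. The generic
fiber is a smooth ample divisor, so it is geometrically irreducible.

The variety $\widetilde W$ lies in $W\times\PP^{m-1}$, and $Y$ is cut out in it by
a section of the ample bundle $\cO_W((d-3b)H)\boxtimes\cO(b)$. So $Y$ is
connected. The map $\pi$ is surjective with connected fibers, so $A$ is connected
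as well.

(b) The tuples $(\ell,g,h,z)$ with $z\in Z$ and $\ell_1(z)=\cdots=\ell_m(z)=0$ form
a vector bundle over $Z$. This irreducible variety maps onto the space of
$(\ell,g,h)$, because $r\ge m$. The conditions in (b) define an open subset of
it, so it suffices to find one tuple which satisfies them.

Take $z$ with trivial stabilizer in $\Aut(Z)$. As $(d-3b)H$ is very ample, we can
choose the $\ell_i$ to vanish at $z$ with independent differentials on $Z$, and to
vanish at no other point of the orbit of $z$. Take $g=0$, and take $h$ nonzero on
the orbit. The fibers over the other points of the orbit are then smooth diagonal
hypersurfaces.

(c) The first assertion is Bertini's theorem. For the second, argue as in (b) with
the tuples satisfying $\ell_1(z)=\cdots=\ell_m(z)=h(z)=0$. These map onto the
space of $(\ell,g,h)$ because $r\ge m+1$. The conditions that $g(z)\ne0$ and that
$d\ell_1,\ldots,d\ell_m,dh$ be independent on $T_zZ$ define a nonempty open
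subset.
\end{prf}

\begin{lemma}\label{nomap}
There is no dominant rational map from $Y$ to $Z$.
\end{lemma}

\begin{prf}
Such a map would give $h^{r,0}(Z)\le h^{r,0}(Y)$. Since $Y$ is a smooth ample
divisor in $\widetilde W$ and $r<n$, the Lefschetz theorem gives
$h^{r,0}(Y)=h^{r,0}(\widetilde W)=h^{r,0}(W)$. For $W=\PP^{n+1}$ this number is
zero, which is already a contradiction.

In general, let $Z'=\{G_1=\cdots=G_{m-1}=0\}$, a smooth variety of dimension
$r+1$. The residue sequence and Kodaira vanishing give an exact sequence
$$H^0(Z',K_{Z'}+3H)\longrightarrow H^0(Z,K_Z)\longrightarrow H^1(Z',K_{Z'})
\longrightarrow0 .$$
The first map is nonzero, since $K_{Z'}+3H$ is globally generated. By Serre
duality and the Lefschetz theorem, $h^1(K_{Z'})=h^{r,0}(Z')=h^{r,0}(W)$. Hence
$h^{r,0}(Z)>h^{r,0}(W)$.
\end{prf}

\section{Proof of the Main Theorem}\label{proof}

Theorem \ref{main} will follow from a statement which compares two moduli.

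\begin{thm}\label{two}
Let $2\le a<b$ and $3b<d$. Let $\delta$ be the degree of a dominant rational
self-map of a very general member of $|dH|$. Then either $\delta$ is divisible by
both $a$ and $b$, or $\delta\equiv1\pmod b$.
\end{thm}

We first determine what the terms in Lemma \ref{spec} can be. Assume that
$d\le n+2$, and take the family of Section \ref{construction} with general
coefficients. Let $k=\CC(Z)$, and let $F\subset\PP^m_k$ be the generic fiber of
$\pi$, so that $k(F)=\CC(A)$. Its equation is (\ref{model}). By Lemma \ref{local},
applied at the point $z_0$, it satisfies the degree formula modulo $b$, both over
$k$ and over the field $\hat k$ attached to $z_0$.

\begin{lemma}\label{unirule}
Every uniruling of $F$ has degree divisible by both $a$ and $b$.
\end{lemma}

\begin{prf}
Divisibility by $b$ follows from Lemma \ref{conseq}. For divisibility by $a$ we
let $F$ degenerate along $Z_1$.

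Let $k'=k(\theta)$ with $\theta^a=h$. The valuation of $k$ defined by $Z_1$ extends
to $k'$, with uniformizer $\theta$ and residue field $k_1=\CC(Z_1)$. In
(\ref{model}) set $e_0=1$ and $e_i=\theta u_i$, and divide by $\theta^a$. The
equation becomes
$$1+g\sum_{i=1}^m\ell_iu_i^a+\theta^{b-a}\sum_{i=1}^m\ell_iu_i^b=0 .$$
Its reduction modulo $\theta$ is an affine chart of the smooth hypersurface
$$F_1=\Big\{g^{-1}u_0^a+\sum_{i=1}^m\ell_iu_i^a=0\Big\}\subset\PP^m_{k_1}.$$
The generic point of this reduction defines a discrete valuation $v$ of $k'(F)$
with residue field $k_1(F_1)$. Apply Lemma \ref{local} to $Z_1$ at the point $z_1$,
with $q=a$ and with no mixed term. It shows that $F_1$ satisfies the degree
formula modulo $a$.

Let $\kappa(y)\supset k(F)$ be a uniruling of degree $f$. Write
$\kappa\otimes_kk'=\prod\kappa_j$ as a product of fields. Then the $\kappa_j(y)$
are unirulings of $F_{k'}$, and their degrees add up to $f$.

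Consider any extension of $v$ to $\kappa_j(y)$. Its residue field is finite over
$k_1(F_1)$, so it has transcendence degree $m-1$ over $k_1$. The field $\kappa_j$
has transcendence degree $m-2$ over $k'$, so its residue field has transcendence
degree at most $m-2$ over $k_1$. By Lemma \ref{ohm}, the residue field of
$\kappa_j(y)$ is ruled over $k_1$. It is therefore a uniruling of $F_1$, and its
degree is divisible by $a$ by Lemma \ref{conseq}. Now (\ref{ef}), summed over $j$,
shows that $a$ divides $f$.
\end{prf}

\begin{lemma}\label{selfmap}
Every dominant rational map $\psi:A\dashrightarrow A$ over $\CC$ has degree $1$
modulo $b$.
\end{lemma}

\begin{prf}
By (\ref{numbers}), a general fiber of $\pi$ is a smooth Fano hypersurface, and so
it is rationally connected. Since $Z$ is not uniruled, $\pi\psi$ contracts these
fibers. Hence $\pi\psi=\sigma\pi$ for a dominant rational self-map $\sigma$ of $Z$,
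which must be an automorphism.

Suppose that $\sigma\ne1$. Let $\iota:\operatorname{Spec}\CC[[x_1,\ldots,x_r]]\to Z$
be the completion at $z_0$, and put $\iota'=\sigma^{-1}\iota$. By Lemma
\ref{choice}(b), the pullback of $A$ along $\iota'$ is a family of hypersurfaces
with smooth closed fiber. It has a section by Hensel's lemma. So its fiber $F'$
over $\hat k$ is smooth and has a rational point.

The map $\psi$ induces a rational map $F'\dashrightarrow F_{\hat k}$ over $\hat k$.
A proper variety which receives a rational map from a variety with a smooth
rational point has a rational point, by the Lang--Nishimura lemma. Thus
$F(\hat k)\ne\emptyset$, contrary to Lemma \ref{conseq}.

So $\sigma=1$, and $\psi$ is a self-map of $F$ over $k$. Its degree is $1$ modulo
$b$ by Lemma \ref{conseq}.
\end{prf}

\noindent\textsl{Proof of Theorem \ref{two}. }
If $d\ge n+3$ then $\delta=1$, so assume that $d\le n+2$. There are only countably
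many possible degrees. By Lemma \ref{spread} it therefore suffices to treat an
integer $\delta$ for which the open set $U$ of that lemma exists.

Choose $(\ell,g,h)$ general. Since $h$ ranges over all of $H^0(W,dH)$, we may assume
that $\{f_1=0\}$ lies in $U$. The generic point of the family (\ref{ft}) then maps
into $U$. So the geometric generic fiber of $\cX$ has a dominant rational self-map
of degree $\delta$. By Lemma \ref{choice}(a) we can apply Lemma \ref{spec}, which
gives
$$\delta=\sum e_i\,[\kappa_i:\CC(A)].$$

Each $\kappa_i$ contains $\CC(A)$, and hence $k=\CC(Z)$. Lemma \ref{nomap} shows
that no index has type (b).

Suppose that $i$ has type (a), say $\kappa_i=\kappa(y)$. Write $\kappa=\CC(V)$ for a
variety $V$. The inclusion $k\subset\kappa(y)$ gives a dominant rational map
$V\times\PP^1\dashrightarrow Z$. It is constant on the general $\PP^1$, because $Z$
is not uniruled. So $k\subset\kappa$, and $\kappa_i$ is a uniruling of $F$. By Lemma
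\ref{unirule} its degree is divisible by $a$ and $b$.

If every index has type (a), then $a$ and $b$ both divide $\delta$. Otherwise
exactly one index has type (c). It has $e_i=1$, and $[\kappa_i:\CC(A)]$ is the
degree of a dominant rational self-map of $A$. Lemma \ref{selfmap} then gives
$\delta\equiv1\pmod b$.
\hfill\rule{1ex}{1.5ex}\vskip2ex

\noindent\textsl{Proof of Theorem \ref{main}. }
Let $\delta=\deg\varphi$. Theorem \ref{two} applies to all pairs with
$2\le a<b\le Q$.

Suppose that $\delta$ is odd. Take $a=2$ and any $b$ with $3\le b\le Q$. The first
alternative of Theorem \ref{two} fails, so $\delta\equiv1\pmod b$. The same
congruence holds for $b\le2$, and (i) follows.

Suppose that $\delta$ is even, and take $b=2\lfloor Q/2\rfloor$. If $b\le2$ there
is nothing to prove. Otherwise the second alternative fails, because $b$ is even.
So $\delta$ is divisible by $b$ and by every $a$ with $2\le a<b$. This is (ii).
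\hfill\rule{1ex}{1.5ex}\vskip2ex

Chen and Stapleton apply their congruences to fibrations in curves of genus one
\cite{CS}. With Theorem \ref{main}, their argument works for abelian fibers of any
dimension.

\begin{cor}
Let $X$ be as in Theorem \ref{main}, with $d\ge13$, and let $p\le Q$ be a prime.
Then $X$ has no dominant rational self-map of degree $p^j$ with $j\ge1$. If the
generic fiber of a dominant rational map $X\dashrightarrow S$ is birational to a
torsor $T$ under an abelian variety $B$ of positive dimension, then $p$ divides the
order of $T$ in $H^1(\CC(S),B)$.
\end{cor}

\begin{prf}
For odd $p$ the number $p^j$ is odd and is not $1$ modulo $p$. For $p=2$ it is even
and is not divisible by $L(4)=12$. So the first assertion follows from Theorem
\ref{main}.

Suppose that the order $e$ of $T$ is prime to $p$. Choose $j\ge1$ with
$p^j\equiv1\pmod e$. Multiplication by $p^j$ maps $T$ to the torsor of class
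$p^j[T]=[T]$, which is isomorphic to $T$. This gives a dominant rational self-map
of $X$ of degree $p^{2j\dim B}$, a contradiction.
\end{prf}

\end{document}
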